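\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\xist}{\xi_{\mathrm{st}}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{ex}{Example}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Overtwisted contact structures on $S^1\times S^2$]{The space of
overtwisted contact structures\\ on $S^1\times S^2$ and its connected sums}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Ding and Geiges found the fundamental group of the tight component of the
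space of contact structures on $S^1\times S^2$. We treat all the other
components, and more generally all overtwisted contact structures on
connected sums of $n\geq 0$ copies of $S^1\times S^2$. The component of such
a structure is weakly homotopy equivalent to the corresponding space of plane
fields, unless its Euler class vanishes and its $d_3$-invariant exceeds that
of the tight structure by some $k\geq 1$. In that case the homotopy groups
agree below degree~$k$, and in degree $k$ there is exactly one
additional~$\Z_2$.
\end{abstract}

\maketitle

\section{Introduction}
The {\em space of contact structures} on a closed oriented $3$-manifold $M$
is an open subset of the space of tangent $2$-plane fields. (All plane fields
are cooriented, and all contact structures are positive.) Given a contact
structure $\xi$, write $\Xi$ and $P$ for its path components in these two
spaces. By Gray stability, $\Xi$ is the quotient of the identity component
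$\Diff_0(M)$ by the subgroup $\Cont_0$ of elements preserving~$\xi$, so it
measures the difference between smooth and contact isotopy. The space $P$ is
simply a component of $\Map(M,S^2)$. We say that the {\em $h$-principle}
holds for $\xi$ if the inclusion $\iota\colon\Xi\to P$ is a weak homotopy
equivalence.

For the tight structure on $S^1\times S^2$, Ding and Geiges~\cite{dige10}
proved that $\pi_1(\Xi)$ and $\pi_0(\Cont_0)$ are infinite cyclic, as a
consequence of their contact geometric computation of the diffeotopy group.
The tight case has since been settled. Min~\cite{min22} found the full
contact mapping class group. Fern\'andez, Mart\'inez-Aguinaga and
Presas~\cite{fmp}, building on Eliashberg--Mishachev~\cite{elmi21}, found
the homotopy type of the contactomorphism group. For tight connected sums
see~\cite{feme22}.

Much less is known about the overtwisted components, cf.\ Problem~31
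in~\cite{etng03}. Eliashberg's classification~\cite{elia89} applies to
families that share an overtwisted disc. Chekanov and Vogel~\cite{voge18}
discovered that this restriction matters: among the overtwisted structures on
$S^3$ there is precisely one for which $\iota$ is not injective on~$\pi_1$.
In the other direction, Fern\'andez~\cite{fern24} proved the $h$-principle
whenever the Euler class violates the Bennequin--Eliashberg bound on some
surface. His theorem does not apply to closed manifolds with vanishing Euler
class.

In this paper we decide, for every overtwisted contact structure on $S^3$, on
$S^1\times S^2$, and on connected sums of copies of $S^1\times S^2$, whether
the $h$-principle holds. Where it fails, we find the first degree in which it
does so, and the kernel of $\iota$ in that degree. Every degree occurs, and
the kernel is always~$\Z_2$. On $S^3$, for instance, the $h$-principle holds
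exactly for $d_3\leq-1/2$, and the Chekanov--Vogel loop is the first of a
sequence of essential spheres, one in each dimension.

Like Vogel, we sweep the manifold out by spheres and study their
characteristic foliations by the methods of Giroux~\cite{giro00}. The new
ingredient is a pair of inequalities for an overtwisted sphere with tight
sides. They are stated, with the main theorem, in
Section~\ref{section:result}, and proved in Sections \ref{section:linking}
and~\ref{section:retro}. Sections \ref{section:sweep}
and~\ref{section:marking} deduce the $h$-principle in the asserted range.
Sections \ref{section:parity} and~\ref{section:reduction} determine the first
kernel. In Section~\ref{section:cont} we return to $S^1\times S^2$ and
compute the two groups considered by Ding and Geiges.

\section{The space of overtwisted contact structures}
\label{section:result}
Let $M$ be the connected sum of $n\geq0$ copies of $S^1\times S^2$, with
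$M=S^3$ for $n=0$, and let $\xist$ be its tight contact structure. If the
Euler class $e(\xi)$ vanishes, set
\[ d(\xi):=d_3(\xi)-d_3(\xist)\in\Z ,\]
where $d_3$ is Gompf's invariant~\cite{gomp98}, normalised by
$d_3(S^3,\xist)=-1/2$. Each integer is attained by one isotopy class of
overtwisted structures.

\begin{thm}
\label{thm:main}
Let $\xi$ be an overtwisted contact structure on~$M$.
\begin{itemize}
\item[(a)] If $e(\xi)\neq0$, or if $e(\xi)=0$ and $d(\xi)\leq0$, then
$\iota\colon\Xi\to P$ is a weak homotopy equivalence.
\item[(b)] If $e(\xi)=0$ and $d(\xi)=k\geq1$, then
$\iota_\#\colon\pi_j(\Xi)\to\pi_j(P)$ is surjective for all~$j$ and bijective
for $j<k$. For $j=k$ its kernel is isomorphic to~$\Z_2$.
\end{itemize}
\end{thm}

A non-zero Euler class is non-zero on an embedded sphere, so that case is due
to Fern\'andez~\cite{fern24}. {\em From now on all Euler classes vanish.}

A {\em slab} is a product of $S^2$ with an interval. Fix an area form
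$\omega$ on~$S^2$. A plane field on a slab is the kernel of a form
$\alpha=i_{X_t}\omega+u_t\,dt$, where the vector field $X_t$ directs the
characteristic foliation of $S^2\times\{t\}$. The contact condition reads
\begin{equation}
\label{eqn:contact}
u_t\dv X_t-X_tu_t-\omega(X_t,\dot X_t)>0 .
\end{equation}
So the divergence does not vanish at a zero of $X=X_t$, and its sign is
called the sign of the zero. A zero of finite multiplicity is topologically a
node, a saddle or a saddle-node. A {\em separatrix} is an orbit bounding a
hyperbolic sector, and a {\em connection} is an orbit that is a separatrix at
both ends. An orbit from a negative to a positive zero is a {\em retrograde}
connection. A {\em cycle} is a closed orbit or a coherently oriented closed
chain of orbits and zeros. Write $G_+(X)$ for the union of the positive zeros
and the orbits ending there, and $G_-(X)$ for the union of the negative zeros
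and the orbits starting there.

A sphere is {\em tight} if it has a tight neighbourhood, and {\em
overtwisted} otherwise. By Gray stability, tightness of a sphere and
overtwistedness of an open set persist under small perturbations. Besides the
basic theory in~\cite{geig08}, we use the following results.

\begin{itemize}
\item[(F1)] The characteristic foliation determines the germ of the contact
structure. A sphere with isolated zeros, no cycle and no retrograde
connection is convex. The graphs $G_\pm$ then have Euler characteristic~$1$,
and the sphere is tight if and only if one of them, or equivalently each, is
a tree~\cite{giro91,giro00}.
\item[(F2)] If the complement of a tight sphere is tight, so is the whole
manifold. In particular, a slab all of whose levels are tight is tight. On
$M$ with finitely many balls removed there is exactly one tight structure
with prescribed tight boundary, up to isotopy rel
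boundary~\cite{coli97,elia92}.
\item[(F3)] A slab with tight boundary is tight if its levels are convex
except for one, which has non-degenerate zeros, no cycle and a single
connection~\cite[Section~2.3]{voge18}.
\item[(F4)] Among the plane fields that equal a given contact germ near an
overtwisted disc, and near a disjoint compact set with connected complement,
the inclusion of the contact structures is a weak homotopy
equivalence~\cite{elia89}, \cite[Thm.~1.2]{bem15}.
\item[(F5)] Let $\xi$ be the structure on $S^3$ with $d(\xi)=1$, obtained by
a half Lutz twist along a Hopf fibre. Then
$\pi_0(\Cont_0)\cong\Z_2\oplus\Z_2$~\cite{voge18}.
\end{itemize}

The structure in (F5) is invariant under a circle of rotations generating
$\pi_1(\Diff_0(S^3))=\pi_1(\SO_4)$, see~\cite{hatc83}. So in that case
$\pi_1(\Xi)$ has order~$4$, whereas $\pi_1(P)\cong\pi_4(S^2)$ has order~$2$.

A slab with tight boundary can be capped off by two tight balls. The
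invariant $d$ of the resulting structure on $S^3$ will be called the {\em
defect} $\delta$ of the slab. It is additive, and it vanishes for tight
slabs. A {\em wall} is an overtwisted sphere whose complement in some
neighbourhood is tight. Its defect is that of a thin slab around it.

\begin{prop}
\label{prop:wall}
Every wall has defect $\delta\geq1$. If its zeros have finite multiplicity,
it carries at least $\delta+1$ retrograde connections.
\end{prop}

The proposition will be used as follows. A family is flexible if each of its
members has infinitely many overtwisted spheres in a fixed sweep-out. Any
other overtwisted structure is tight apart from finitely many walls, whose
defects add up to~$d$. By the first inequality this cannot happen for
$d\leq0$. By the second it happens only in codimension at least~$d$.

\section{From a wall to a linking number}
\label{section:linking}
Let $S$ be a sphere with characteristic foliation~$X$, and let $J$ be the
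rotation through $\pi/2$ for a metric with area form~$\omega$. Choose a
function $u$ with $u\dv X\geq0$, the inequality being strict at the zeros. For
small $\kappa>0$ the pair
\[ X_t=X-tJX,\qquad u_t=\kappa u \]
satisfies (\ref{eqn:contact}) near $t=0$, because
$\kappa|Xu|\leq|X|^2/2+C\kappa^2$. By (F1) this is a model for a
neighbourhood $S^2\times[-\varepsilon,\varepsilon]$ of~$S$. The zeros do not
move, and elsewhere $X_t$ turns to the right as $t$ increases. Such rotated
families go back to Duff~\cite{duff53}.

With $\varepsilon$ fixed, a small perturbation of $X$ makes the model {\em
generic}: the zeros are non-degenerate, each $X_t$ has at most one
connection, and $X_{\pm\varepsilon}$ have none. If moreover no $X_t$ has a
cycle, only finitely many levels carry a connection. By (F1) to (F3) the slab
is then tight, unless the graphs $G_\pm$ fail to be trees on some level
without connections.

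A {\em cap} is a disc in $S$ consisting of a non-degenerate node and
concentric circles transverse to the characteristic foliation.

\begin{lem}
\label{lem:cap}
Let $D\subset S$ be a cap. If the closure of $S\setminus D$ has a tight
neighbourhood, then $S$ is tight.
\end{lem}

\begin{proof}
Suppose $S$ is overtwisted. In an arbitrarily thin generic model, some level
then has a cycle, or embedded circles in both $G_+$ and~$G_-$. A cycle
misses~$D$, and so does the graph whose sign is opposite to that of the node.
A perturbation of the cycle, or the elimination lemma applied along the
circle, produces a closed leaf. It bounds a disc as close to $S\setminus D$
as we please.
\end{proof}

\begin{lem}
\label{lem:cycle}
Suppose the levels $t=\pm\varepsilon$ of the model are tight and the zeros
have finite multiplicity. Let $g$ be a function with $|g|<\varepsilon$ that
is constant near the zeros. Then $Y=X-gJX$ has no cycle.
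\end{lem}

\begin{proof}
Otherwise there is an embedded cycle. Perturb $X$ so as to remove the
saddle-nodes on it, keeping $X_{\pm\varepsilon}$ tight. Each corner of the
cycle can now be bypassed along an orbit of~$Y$. This gives an embedded
circle that avoids the zeros and is so nearly tangent to $Y$ that
$X_{-\varepsilon}$ and $X_\varepsilon$ cross it in opposite directions.

Let $D$ be a disc bounded by this circle. The Bennequin--Eliashberg
inequality~\cite{elia92} for the field leaving $D$ says that the negative
zeros in $D$ have index sum at most~$0$. For the field entering $D$ it says
the same of the positive zeros. But the total index is~$1$.
\end{proof}

Now consider a slab $S^2\times[0,1]$ in which all $X_t$ have the same
non-degenerate zeros, and where $X_0$ and $X_1$ are tight and have no
connections. Choose a source~$a$. For $i=0,1$, let $c_i$ be the sum of those
edges of the tree $G_+(X_i)$ that point towards~$a$. These are disjoint arcs
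matching the other sources with the positive saddles, so $c_1-c_0$ is a
closed chain. Let $\varphi$ be its winding number function in the plane
$S^2\setminus\{a\}$. The next lemma is a Pontryagin--Thom computation; for
bypass attachments, computations of this kind were made by
Huang~\cite{huan11}.

\begin{lem}
\label{lem:hopf}
The defect of the slab is $\delta=\sum_q\ind(q)\,\varphi(q)$, summed over the
negative zeros.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the space of pairs $(X,u)$ such that $u$ vanishes
transversely along a single circle, and $Xu<0$ there. It is homotopy
equivalent to the space of cooriented circles in~$S^2$, and hence simply
connected. Our plane field is a path $v_t=(X_t,u_t)$ of nowhere zero sections
of the trivial bundle $TS^2\oplus\R$, whose ends may be taken
in~$\mathcal A$. Closing it up inside $\mathcal A$ gives a loop of
null-homotopic maps $S^2\to S^2$, that is, an element of $\pi_3(S^2)=\Z$. A
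tight ball with convex boundary is foliated by convex spheres away from its
centre, so it corresponds to a path in~$\mathcal A$. Hence this Hopf
invariant equals $\delta$ up to a universal sign.

Prolong the path inside $\mathcal A$ at both ends. First cancel the pairs of
zeros along the arcs of~$c_i$, starting from the leaves of the tree. Then
shrink $\{u>0\}$ along the flow to a small disc about~$a$. Choose small discs
$D_t$ about $a$ with $X_t$ pointing outwards, and functions $u_t^0$ that are
positive inside $D_t$ and negative outside. We may assume $u_t=u_t^0$ on
$D_t$ and at both ends of the path. The path $(X_t,u_t^0)$ lies
in~$\mathcal A$. It differs from $v$ only on the ball
$\bigcup_t(S^2\setminus D_t)\times\{t\}$, where it never takes the direction
$(0,1)$.

The Hopf invariant is therefore the linking number, in this ball, of the
preimages under $v$ of the directions $(0,1)$ and $(0,-1)$. The first is a
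closed curve projecting to $c_1-c_0$. The second consists of the vertical
segments over the negative zeros, oriented according to their indices. This
proves the formula up to a universal sign.

If that sign were negative, the arguments up to the end of
Section~\ref{section:marking} would apply to $-\delta$ and $-d$. They would
prove the $h$-principle for the structure in~(F5), which is false.
\end{proof}

The proof depends only on the homotopy class of the path of plane fields.
Suppose in addition that $X_1$ points to the right of~$X_0$, or agrees with
it, at every point. Then $\varphi$ does not decrease along the orbits of
either field: it goes up by $1$ when an orbit of $X_0$ crosses~$c_1$, or an
orbit of $X_1$ crosses~$c_0$. Choose a sink~$b$, and let $c'$ be the sum of
the edges of $G_-(X_0)$ that point away from~$b$. These match the negative
saddles with the other sinks, so
\begin{equation}
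\label{eqn:cross}
\delta=\varphi(b)+\#\{\text{crossings of $c'$ with $c_1$}\}.
\end{equation}
The same holds with the roles of $X_0$ and $X_1$ exchanged.

\begin{proof}[Proof of the first inequality in Proposition~\ref{prop:wall}]
Take a thin model for the wall and make it generic. It is still overtwisted,
with tight boundary and the same defect. By Lemma~\ref{lem:cycle} there are
no cycles. So there is a first level $t_0$ at which $G_-$ ceases to be a
tree, and it carries a retrograde connection $\gamma$ from $q$ to~$p$. The
levels below $t_0$ are tight. We may therefore compute $\delta$ from
(\ref{eqn:cross}), with $X^0$ a level just below $t_0$ and
$X^1=X_\varepsilon$ as the two ends.

Let $\sigma$ be the separatrix of $q$ for $X^0$ that is close to~$\gamma$. It
turns left at~$p$. After $t_0$ it turns right instead; let $b$ be the sink it
then reaches. Since this destroys the tree, $b$ lies in the component of
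$G_-(X^0)\setminus\sigma$ containing~$q$. So $\sigma$ belongs to~$c'$.

One stable separatrix $\tau$ of $p$ for $X^1$ arrives in the quadrant between
$\gamma$ and the left outgoing separatrix of~$X_{t_0}$. It is thus crossed
by~$\sigma$. Let $a$ be the source of the opposite stable
separatrix~$\tau'$. Then $\tau$ belongs to~$c_1$, and there is at least one
crossing.

On one side of~$\tau'$, the nearby orbits of $X^1$ cross the right outgoing
separatrix of $p$ for~$X^0$, which leads to~$b$. So $b$ can be reached from
$a$ along orbits of the two fields, and $\varphi(b)\geq0$. Hence
$\delta\geq1$.
\end{proof}

\section{Counting retrograde connections}
\label{section:retro}
Let $X$ be the foliation on a wall, with zeros of finite multiplicity. By
Lemma~\ref{lem:cycle} and the Poincar\'e--Bendixson theorem, every regular
orbit runs from one zero to another. Let $\gamma_1,\ldots,\gamma_m$ be the
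retrograde connections, with $\gamma_i$ running from $q_i$ to~$p_i$. A wall
is not convex, so $m\geq1$.

The {\em left chain} of $\gamma_i$ is the maximal broken orbit through
$\gamma_i$ in which consecutive orbits bound a hyperbolic sector on their
left. The orbits just to the left of $\gamma_i$ follow this chain from a
positive zero $a_i^L$ to a negative zero~$b_i^L$. Two left chains that share
an orbit coincide. Define the right chain and $a_i^R$, $b_i^R$ in the same
way.

Let $F_+$ be the union of the positive zeros and the orbits joining two of
them. We define directed graphs $T^+$ and $T^-$, each with $m$ edges, whose
vertices are the components of~$F_+$. In both, the head of the $i$th edge is
the component of~$p_i$. Its tail is the component of $a_i^L$ in~$T^+$, and
that of $a_i^R$ in~$T^-$.

\begin{lem}
\label{lem:trees}
The graphs $T^\pm$ are trees. In either of them, at most $m-\delta$ edges
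point away from any given vertex.
\end{lem}

An edge points away from its own tail, so the lemma gives $m\geq\delta+1$.
This will complete the proof of Proposition~\ref{prop:wall}.

\begin{proof}
Choose a small flow box about a point of each~$\gamma_i$, meeting no other
separatrix. Let $f\geq0$ be positive exactly in the interiors of the boxes.
Build the model with $u=0$ on the boxes. For small $s>0$ the graphs
$t=\pm sf$ then have the characteristic foliations $X^\pm=X\mp sfJX$.

For $X^+$, the separatrix of $q_i$ along $\gamma_i$ is deflected to the right
and follows the right chain to~$b_i^R$. Any further box on the way deflects
it to the same side. Similarly, the separatrix of $p_i$ comes from $a_i^L$
along the left chain. For $X^-$, left and right are exchanged. So $X^\pm$
have no retrograde connections, and by Lemma~\ref{lem:cycle} no cycles. The
two graphs are therefore convex, and transverse contact flows push them off
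the wall to either side. It follows that they are tight and bound a slab of
defect~$\delta$. Collapsing the components of $F_+$ in the tree $G_+(X^\pm)$
gives~$T^\pm$, which is thus a tree.

We show that at least $\delta$ edges of $T^+$ point towards any given vertex.
The argument for $T^-$ is symmetric. This number is larger at the head of an
edge than at its tail, so it suffices to consider the vertex containing
$a=a_j^L$ for some~$j$. Put $b=b_j^L$.

To apply (\ref{eqn:cross}) to $X_0=X^-$ and $X_1=X^+$, perturb $X$ by an
amount that is small compared with~$s$. A degenerate node or saddle is to
become a non-degenerate one, a saddle-node is to become a node and a saddle,
and all connections of $X^\pm$ are to be broken. We keep the names $a_i^L$,
$b_i^L$ for the resulting nodes. The new graphs $G_\pm$ lie close to the old
ones. So every edge of $G_+(X^+)$ that meets the $i$th box still comes from
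$a_i^L$ along the left chain of~$\gamma_i$, and every edge of $G_-(X^-)$ that
meets this box follows the same chain to~$b_i^L$.

The two fields agree outside the boxes, so only the boxes produce crossings.
Inside the boxes, the edges of all four graphs tend to the $\gamma_i$ as
$s\to0$. An orbit from $a$ to $b$ at a fixed small distance from the left
chain of $\gamma_j$ therefore crosses neither $c_0$ nor~$c_1$. Hence
$\varphi(b)=0$.

At most one edge of $c_1$ starts at a given source, and at most one edge of
$c'$ ends at a given sink. Along a left chain these two edges cross at most
once, since all crossings have the same sign. So each left chain contributes
at most $1$ to~(\ref{eqn:cross}).

Suppose the edges of $T^+$ that belong to the left chain of $\gamma_i$ all
point away from~$a$. Remove them from the unperturbed tree $G_+(X^+)$. The
component of $a_i^L$ contains~$a$, contains every edge ending in it, and
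misses the boxes of this chain. It persists as a subtree under the
perturbation. So the edge of $c_1$ at~$a_i^L$, if there is one, misses those
boxes, and the chain contributes nothing. Thus $\delta$ is at most the number
of edges pointing towards~$a$.
\end{proof}

Reversing the coorientation replaces $X$ by $-X$ and preserves the defect.
So the lemma has a counterpart for the negative zeros.

\begin{ex}
Take a negative saddle $q$ and a positive saddle $p$, joined by two
retrograde connections. In each of the two complementary discs put one source
and one sink, with a separatrix from the source to $q$ and one from $p$ to
the sink. If both connections are broken to the right, or both to the left,
$G_+$ becomes a tree. If they are broken in opposite senses it does not. So
this is a wall, and its defect is $1$ by Proposition~\ref{prop:wall}. Levels
with two retrograde connections already play a central role in~\cite{voge18}.
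\end{ex}

\section{Sweeping out by spheres}
\label{section:sweep}
Choose a Morse function $h$ on $M$, with distinct critical values, such that
the components of its regular level sets are spheres. We call these spheres
the {\em regular levels}. Near each critical point fix oriented coordinates
in which $h$ equals $\pm(x^2+y^2\pm z^2)$ plus a constant. Let
$\Xi'\subset\Xi$ and $P'\subset P$ consist of the plane fields that equal
$\ker(dz+x\,dy-y\,dx)$ near the critical points, on neighbourhoods that are
uniform over compact families.

By the parametric Darboux theorem, $\Xi'$ and $P'$ are the homotopy fibres of
the evaluation maps from $\Xi$ and $P$ to a product of $2$-spheres, one for
each critical point. In particular they are connected, and $\Xi'\to P'$ has
the same homotopy fibre as $\Xi\to P$. Define
\[ \Sigma:=\{\xi'\in\Xi'\colon\text{only finitely many regular levels are
overtwisted}\}.\]

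We first get rid of the singular levels. Near a critical point of index $1$
or $2$ the level sets are $x^2+y^2-z^2=t$. They belong to two spheres for
$t<0$ and to a single sphere $S_3^t$ for $t>0$. Given a compact family
in~$\Xi'$, fix a small solid cylinder about the $z$-axis on which all its
members are standard, and a small $t_0>0$. Inside the cylinder, for
$|t|\leq2t_0$, replace the level set by two caps $z=\pm g_t(x^2+y^2)$. Here
$g_t>0$ decreases in~$t$, and $g_t^2\geq x^2+y^2-t$, with equality near the
side of the cylinder and for $t\leq-t_0$. We obtain two disjoint families of
spheres $S_1^t$, $S_2^t$. Let $H_t$ be the part of the cylinder between the
caps.

\begin{lem}
\label{lem:pants}
For $t<0$, the sphere $S_i^t$ is tight if and only if the level it replaces
is tight. For $t>0$, the sphere $S_3^t$ is tight if and only if $S_1^t$ and
$S_2^t$ are, and then $S_1^t\cup H_t\cup S_2^t$ has a tight neighbourhood.
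\end{lem}

\begin{proof}
The first statement, and the `only if' of the second, follow from
Lemma~\ref{lem:cap}. Suppose $S_1^t$ and $S_2^t$ are tight. By (F2) we may
move them slightly towards $H_t$ and assume them convex. In the standard
$\R^3$, extend the two caps to disjoint convex spheres away from~$H_t$. By
Giroux's realisation lemma~\cite{giro91}, an isotopy fixed near the caps
gives these spheres the foliations of $S_1^t$ and~$S_2^t$. By (F1), a
neighbourhood of $S_1^t\cup H_t\cup S_2^t\supset S_3^t$ embeds in the
standard~$\R^3$.
\end{proof}

The {\em slices} of $M$ are the regular levels, with those for $|t|\leq t_0$
replaced by $S_1^t$ and~$S_2^t$, including $t=0$. They are pairwise disjoint.
By the lemma, $\Sigma$ consists of the structures with finitely many
overtwisted slices, and the junction $t=t_0$ may be moved without
affecting~$\Sigma$.

For a structure in $\Sigma$, (F2) and the lemma show that the overtwisted
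slices are walls, and that their complement is tight. There is at least one
wall. Replacing a thin slab about each wall by a tight one produces~$\xist$,
so
\begin{equation}
\label{eqn:sum}
d(\xi)=\sum_{\mathrm{walls}}\delta .
\end{equation}
Put $k=\max(d(\xi),0)$. Proposition~\ref{prop:wall} now gives the following.

\begin{lem}
\label{lem:sigma}
If $d(\xi)\leq0$, then $\Sigma$ is empty. In general, a structure lies
outside $\Sigma$ if and only if it is overtwisted on $k+1$ disjoint open
slabs of regular levels. In particular, $\Sigma$ is closed. \qed
\end{lem}

A zero of multiplicity $\ell$ is unfolded by $\ell-1$ functions, and a
connection by one function, the distance between the two separatrices on a
transversal. Write $c$ for the total number of these {\em unfolding
functions} on a slice.

\begin{lem}
\label{lem:generic}
After a small perturbation, a smooth family in $\Xi'$ over a compact
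$j$-manifold has the following properties. All zeros on slices have finite
multiplicity. For any member of the family and any $r$ distinct slices, the
unfolding functions have independent differentials with respect to the $j$
parameters of the family and the $r$ parameters of the slices. In particular,
$\sum(c-1)\leq j$.
\end{lem}

\begin{proof}
The contact condition is open. So the foliations can be perturbed
arbitrarily away from the critical points of~$h$, and independently on
different slices. Near the critical points all zeros are non-degenerate
nodes. The statement about zeros is multijet transversality: the
linearisation has rank at least~$1$, so we are dealing with zeros of a
function of one variable. Over the submanifold where given degenerate zeros
persist, the separatrices depend differentiably on the parameters, to any
finite order. A perturbation near one point of a connection changes its
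unfolding function and none of the others. Now apply Sard's theorem in
countably many charts.
\end{proof}

We call such a family {\em generic}. At a point of $\Sigma$ in a generic
family, Proposition~\ref{prop:wall} and (\ref{eqn:sum}) give
\begin{equation}
\label{eqn:codim}
j\geq\sum_{\mathrm{walls}}(c-1)\geq\sum_{\mathrm{walls}}(m-1)\geq k .
\end{equation}
Hence $\pi_j(\Xi',\Xi'\setminus\Sigma)$ is trivial for $j<k$.

\section{Marking a family by overtwisted discs}
\label{section:marking}
From here on, an overtwisted disc is a contact embedding of the standard
germ. A {\em marking} of a family of plane fields over a compact polyhedron
consists of finitely many subpolyhedra that cover it, and a continuous family
of overtwisted discs over each, such that different discs are disjoint
wherever both are defined. This is the `overtwisted basis' of Borman,
Eliashberg and Murphy, and the next lemma is a version of
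\cite[Thm.~1.6]{bem15}.

\begin{lem}
\label{lem:fill}
Let a family of plane fields over a disc be contact and marked over the
boundary. Then it is homotopic rel boundary to a family of contact structures
with a marking that extends the given one. This {\em marked filling} is
unique up to homotopy rel boundary through families of contact structures.
The same holds in $P'$ and~$\Xi'$, for discs missing the critical points.
\end{lem}

\begin{proof}
Make the family radially constant on a collar and extend the marking over it.
Cover the rest by small cells. Over each cell, homotope the plane fields in a
tiny ball, missing all other discs, so that they contain an overtwisted disc
there. Now triangulate, and proceed by induction over the skeleta. The discs
defined over a whole simplex can be made constant by an isotopy, and (F4)
applies relative to these discs and to the boundary of the simplex. A disc
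defined over a simplex is defined over its faces, so the steps are
compatible.

Two marked fillings form a marked family over a sphere that bounds a disc of
plane fields. So uniqueness follows from existence.
\end{proof}

Applied to families that are constant on the boundary, the lemma shows that
$\Xi\to P$ and $\Xi'\to P'$ are surjective on all homotopy groups. These maps
have the same homotopy fibre, so their kernels are isomorphic. We may
therefore work with either.

\begin{prop}
\label{prop:flex}
The inclusion $\Xi'\setminus\Sigma\to P'$ is a weak homotopy equivalence.
\end{prop}

\begin{proof}
Take a family in $P'$ over the cube $I^j$ whose boundary lies in
$\Xi'\setminus\Sigma$. Let $N>(k+1)3^j$. By compactness there is an $\eta>0$
such that each structure over $\partial I^j$ has $N$ overtwisted regular
levels whose heights are more than $2\eta$ apart. Subdivide $\partial I^j$
into small cubes. Over each of them we then have $N$ families of overtwisted
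discs, lying in slabs of regular levels, of height less than~$\eta$, centred
at such levels.

Any one of these slabs meets at most one of the $N$ slabs of another cube,
and each cube has fewer than $3^j$ neighbours. Going through the cubes one at
a time, we can thus select $k+1$ slabs for each, disjoint from those already
selected for its neighbours. This marks the boundary.

Apply Lemma~\ref{lem:fill}, inserting $k+1$ discs at different regular
heights over each interior cell. By Lemma~\ref{lem:sigma}, the filling
misses~$\Sigma$.
\end{proof}

Together with Lemma~\ref{lem:sigma} and (\ref{eqn:codim}), this proves all of
Theorem~\ref{thm:main} except for the statement about the kernel in
degree~$k$. For the next two sections let $d(\xi)=k\geq1$.

\section{Counting modulo two}
\label{section:parity}
We need Giroux's crossing lemma~\cite{giro00}: as a level moves through a
retrograde connection from $q$ to~$p$, the separatrix of $q$ passes that of
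$p$ from left to right, with non-zero speed. The proof also covers the centre
manifold of a saddle-node. Indeed, the contact condition gives
$L_X\alpha=\lambda\alpha-g\,dt$ with $g>0$. Along the connection, let $V$ be
tangent to the surface swept out by the stable or centre manifolds of~$p$,
with $dt(V)=1$. Then $\alpha(V)$ is positive near~$p$, and along the flow it
can only change sign from positive to negative. So it is positive throughout.
For the unstable manifolds of $q$ it is negative for the same reason.

Consider a wall with non-degenerate zeros whose only connections are the
retrograde ones. For a nearby contact structure, each $\gamma_i$ persists on
a unique level~$t_i$. No other connections appear, and by
Lemma~\ref{lem:cycle} no cycles, so all other nearby levels are convex. If
they are all tight, and the $t_i$ take $s$ distinct values, then
Proposition~\ref{prop:wall} gives
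\begin{equation}
\label{eqn:groups}
\delta\leq m-s .
\end{equation}

Call a point of $\Sigma$ {\em regular} if all its walls are of this kind,
with $m=\delta+1$. By (\ref{eqn:groups}), near a regular point $\Sigma$ is
the submanifold of codimension $k$ given by the equations $t_1=\ldots=t_m$
for each wall. A small $k$-disc transverse to it will be called a {\em normal
disc}. Regular points exist: put the example from Section~\ref{section:retro}
on $k$ slices, and a tight structure on the complement.

\begin{prop}
\label{prop:parity}
A normal disc is not homotopic rel boundary into $\Xi'\setminus\Sigma$.
\end{prop}

By Proposition~\ref{prop:flex}, this implies that the kernel in degree $k$ is
not trivial.

Suppose the proposition is false. Then there is a generic family over
$D^{k+1}$ whose boundary meets $\Sigma$ transversely in one point. Write
$\Sigma$ also for its preimage in~$D^{k+1}$. It is a $1$-manifold near the
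regular points. By (\ref{eqn:codim}), at any other point one wall has
$c=\delta+2$, and the remaining walls are as for a regular point. There are
only countably many such points, and we may assume that their walls avoid the
junctions.

We show that each of them has arbitrarily small disc neighbourhoods whose
boundary meets $\Sigma$ transversely in an even number of regular points. The
singular set of $\Sigma$ is countable and compact, so it can then be covered
by finitely many disjoint such discs. Outside them, $\Sigma$ would be a
compact $1$-manifold with an odd number of boundary points, which is absurd.

We restrict to the submanifold of parameters where the remaining walls
persist, and so consider a single wall. There are two cases.

\begin{lem}
If $m=\delta+2$, then $\Sigma$ consists locally of an even number of rays.
\end{lem}

\begin{proof}
The differences $t_i-t_1$ are local coordinates. For
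$A\subset\{1,\ldots,m\}$, let $T_A$ be the graph whose $i$th edge is taken
from $T^+$ for $i\in A$, and from $T^-$ otherwise. A level lying above
exactly those $t_i$ with $i\in A$ is tight if and only if $T_A$ is a tree. By
(\ref{eqn:groups}), $\Sigma$ has one ray for each proper non-empty $A$ with
this property, and no other points.

Represent an edge by the sum of its end points in the $m$-dimensional
$\Z_2$-vector space of even sums of vertices. Then $m$ edges form a tree if
and only if their determinant is~$1$. By multilinearity, the sum of the
determinants of all $T_A$ is the determinant of the graph $T^0$ whose $i$th
edge joins the $i$th tail of $T^-$ to the $i$th tail of~$T^+$. Since $T^+$
and $T^-$ are both trees, it suffices to show that $T^0$ is not a tree.

Suppose it is. Then every vertex is a tail in $T^+$ or in~$T^-$. Let
$\ell(v)$ be the number of edges of $T^+$ pointing away from~$v$. By
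Lemma~\ref{lem:trees} we have $\ell\leq2$, and $\ell$ drops by $1$ along each
edge. If two vertices of $T^+$ were not tails, then $\ell\geq1$ everywhere,
so no head would be a tail in~$T^+$. But $T^-$ has a vertex that is not a
tail. This vertex is a head, and so it would be a tail in neither tree. Hence
the $m$ tails of $T^+$ are distinct, and likewise those of~$T^-$.

So $T^0$ is a directed path $E_0,\ldots,E_m$, whose $i$th edge may be assumed
to join $E_{i-1}$ to~$E_i$. When we collapse the components of $F_+$
in~$S^2$, this path becomes an embedded arc made up of the stable manifolds
of the~$q_i$. All the $\gamma_i$ leave the arc on the same side. Let
$E_{g(i)}$ be the end of~$\gamma_i$. As $T^\pm$ have no loops,
$g(i)\notin\{i-1,i\}$. Thus $g(1)>1$ and $g(m)<m-1$, and there is an $i$ with
$g(i)>i$ and $g(i+1)<i$. The Jordan curve formed by $\gamma_i$ and the arc
from $q_i$ to $E_{g(i)}$ then separates $\gamma_{i+1}$ from its end point.
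This is a contradiction.
\end{proof}

In the second case $m=\delta+1$, and there is either one further connection
or one double zero. Let $\nu$ be the function that unfolds it.

\begin{lem}
\label{lem:box}
In this case the point has arbitrarily small box neighbourhoods such that
$\Sigma$ misses the sides, and meets the top and the bottom transversely in
an odd number of regular points each.
\end{lem}

\begin{proof}
(i) {\em The shape of the wall.} By Lemma~\ref{lem:trees}, at most one edge
of $T^\pm$ points away from a tail, and hence none from a head. So $T^+$ and
$T^-$ are stars with a common centre $F$ containing all the~$p_i$. Likewise,
the negative zeros and the orbits between them form a component $Z$
containing all the~$q_i$, and $m$ attracting components $W_i\ni b_i^R$. After
reversing the coorientation if necessary, we may assume that the negative
zeros are non-degenerate and that no connection joins two of them. The tails
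are distinct, so no chain contains two retrograde connections. The stable
separatrices of the $q_i$ therefore come from components of $F_+$ other
than~$F$.

Let $N$ be a thin disc neighbourhood of the union of $F$ with terminal
segments of the~$\gamma_i$. We choose it such that $\partial N$ consists
alternately of $m$ {\em inlets} $I_i$, transverse to the~$\gamma_i$, and $m$
{\em outlets}. Orbits through an outlet end at negative zeros other than
the~$q_i$. So the component they reach is locally constant along the outlet.
For the outlet to the right of $I_i$ it is~$W_i$.

All this persists for nearby foliations. Let $\sigma_i$ be the separatrix of
$q_i$ that enters $N$ through~$I_i$. Considering $G_-$, we see that {\em a
nearby level without retrograde connections is tight if and only if the
$\sigma_i$ leave $N$ through distinct outlets.}

(ii) {\em The tight levels for $\nu\neq0$.} Let $K$ be the set of points
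whose forward orbit stays in~$N$. For $\nu\neq0$ it is a graph with end
points on the inlets, and its combinatorial type depends only on the sign
of~$\nu$. Call its components {\em pieces}. The backward flow shows that the
union of $K$ with the inlets is a tree. The forward flow shows that
$N\setminus K$ has one component for each outlet. So a level is tight if and
only if each of these components contains one~$\sigma_i$.

Say that an end point on $I_i$ has been {\em passed} if $\sigma_i$ lies to
its right. A piece cuts $N$ into sectors, each lying between two consecutive
end points. A sector contains some number $l$ of whole inlets, $l+1$ outlets,
the right part of one inlet and the left part of one. So it contains as many
$\sigma_i$ as outlets if and only if both or neither of its end points have
been passed. Every sector is a union of components of $N\setminus K$, apart
from points of~$K$, and every such component is likewise the complement of
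disjoint sectors. Hence {\em a level is tight if and only if, for each piece,
all or none of its end points have been passed.}

(iii) {\em The position of the end points.} Let $y_i$ be the point where
$I_i$ meets the stable manifold of~$p_i$, or a chosen centre manifold if
$p_i$ is the double zero. Then $K\cap I_i=\{y_i\}$, with the possible
exception of one inlet, for which $p_i$ is the double zero or the start of
the additional connection. There $K\cap I_i$ lies within a distance
$o(|\nu|)$ of~$y_i$. For the additional connection this holds because $p_i$
has positive divergence: an orbit arriving at distance $\mu$ from the stable
manifold leaves at distance at least $\mu^\theta$ from the unstable one, for
some $\theta<1$. For the double zero, the orbits in question spend a time of
order $|\nu|^{-1/2}$ near~$p_i$, during which they are repelled exponentially
from the centre manifold.

(iv) {\em The count.} Let $t_i$ be the level on which $\sigma_i$ goes
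through~$y_i$. The differences $t_i-t_1$ and the value $\nu_1$ of $\nu$ on
the level $t_1$ are local coordinates. Consider the box
\[ |t_i-t_1|\leq\kappa\rho,\qquad|\nu_1|\leq\rho ,\]
where $\rho\to0$, and $\kappa>0$ is fixed such that $|\nu-\nu_1|\leq\rho/2$
for $|t-t_1|\leq2\kappa\rho$. By (iii) and the crossing lemma, $\sigma_i$
lies to the left of all of $K\cap I_i$ up to a level $t_i-o(\rho)$, and to
the right of it from $t_i+o(\rho)$ on.

On the sides of the box, two consecutive $t_i$ are at least $\kappa\rho/m$
apart. On an interval of levels between them, some $\sigma_i$ leave through
the outlet to their right, and the others through the outlet to their left.
Two of them then share an outlet. So $\Sigma$ misses the sides.

On a face $\nu_1=\pm\rho$, each end point $y\in I_i$ is passed on a unique
level $t_y=t_i+o(\rho)$. By (ii), $\Sigma$ is given by the condition that
$t_y$ be constant on each piece. Since the pieces and inlets form a tree,
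these are $m-1$ equations $t_y=t_{y'}$, and the corresponding differences
$t_i-t_{i'}$ are linearly independent. So $\Sigma$ is the zero set of a map
from the face to $\R^{m-1}$ of degree~$\pm1$.

If there are several pieces, they all meet the exceptional inlet. At a zero
they are thus passed on different levels. The defects add up to $m-1$, so by
Proposition~\ref{prop:wall} a piece with $r\geq2$ end points gives a wall of
defect $r-1$. By Lemma~\ref{lem:generic} and Sard's theorem, for almost every
$\rho$ the zeros are non-degenerate and are regular points of~$\Sigma$. Their
number is therefore odd.
\end{proof}

This completes the proof of Proposition~\ref{prop:parity}.

\section{Reduction to walls of defect one}
\label{section:reduction}
It remains to show that the kernel in degree $k$ has at most two elements. A
generic $k$-dimensional family meets $\Sigma$ transversely in finitely many
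regular points. So $\pi_k(\Xi')$ is generated by
$\pi_k(\Xi'\setminus\Sigma)$ and the normal discs. Here each normal disc is
closed up by the filling from Proposition~\ref{prop:flex}, and joined to the
base point outside~$\Sigma$.

\begin{lem}
It suffices to use normal discs at points with $k$ walls of defect~$1$.
\end{lem}

\begin{proof}
We may assume $k\geq2$. Call a regular point {\em good} if its normal disc
lies in the subgroup of $\pi_k(\Xi',\Xi'\setminus\Sigma)$ generated by these
special ones. Goodness depends only on which slices are walls, and on their
foliations. For by (F1), two structures with the same data can be made to
agree near the walls, and by (F2) they are then joined through structures
that are tight off the walls. Also by (F2), any wall can be replaced by any
other of the same defect. So we may deform the foliation on a wall, and
goodness is unchanged as long as the normal disc persists.

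Suppose some wall has $m\geq3$. Parts (i) and (ii) of the preceding proof
apply to it, with a single piece. This piece is a tree with $m$ end points.
So the second stable separatrix of $p_1$ comes from a source $a\in F$, and
there are further edges at~$a$. Let $p'$ be the end of an edge next to $ap_1$
in the cyclic order at~$a$. Change the foliation inside $N$ by sliding an
unstable separatrix of $p_1$ across the strip of orbits between these two
edges, until it hits~$p'$.

No cycle arises, and nothing changes outside~$N$. So the criterion in (i)
continues to hold, and the sphere remains a wall of defect $m-1$. Before the
end of the slide there is a single piece. Thus $\Sigma$ is still given by
$t_1=\ldots=t_m$, and the normal disc persists.

At the end we are in the situation of Lemma~\ref{lem:box}, with our normal
disc as the bottom of the box. It is homotopic to the top, which is a sum of
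normal discs. On the top, a separatrix of $p'$ comes from the inlet $I_1$
instead of from~$a$, so there are two pieces. The wall has thus been replaced
by one or two walls, whose centres $F$ are disjoint proper parts of the old
one. The lemma follows by induction on the sum, over all walls, of the square
of the number of zeros in the centre.
\end{proof}

Call two overtwisted discs {\em equivalent} if they are joined by a finite
sequence of overtwisted discs in which consecutive ones are disjoint. Nearby
discs are equivalent, since both miss a parallel copy. So the equivalence
classes are transported along paths of contact structures, in a way that
depends only on the homotopy class of the path. By Lemma~\ref{lem:fill}, the
kernel of $\pi_1(\Xi)\to\pi_1(P)$ acts transitively on them. Hence, by (F5),
the structure on $S^3$ with $d=1$ has at most two classes. Removing Darboux
balls does not change the set of classes, because such balls can be shrunk
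towards points missed by the discs in question.

A {\em system} consists of a structure in~$\Xi$, disjoint balls
$B_1,\ldots,B_k$ with tight complement, and overtwisted discs
$D_i\subset B_i$. Each $B_i$ is required to be contactomorphic to the
complement of a Darboux ball in that structure on~$S^3$. Choose discs
$D_i'\subset B_i$, inequivalent to $D_i$ in $B_i$ if possible. Mark the
boundary of the constant family over $[0,1]^k$ by $D_i$ on the face $x_i=0$,
and by $D_i'$ on the face $x_i=1$. The marked filling defines an element
\[ z\in\ker\bigl(\pi_k(\Xi)\to\pi_k(P)\bigr).\]
A disc may be replaced by a disjoint one, since a face can be marked by both.
So $z$ depends only on the system. The same construction with $D_i'$
equivalent to~$D_i$, for some~$i$, gives the trivial element.

A normal disc at a point with $k$ walls of defect $1$ can be taken to be a
product of $k$ paths, supported in thin slabs about the walls. Its faces are
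marked by discs near overtwisted levels in these slabs, and the discs in
Proposition~\ref{prop:flex} can be chosen disjoint from them. Gray stability
in each slab makes the family constant. The slab is the complement of two
Darboux balls in~$S^3$. Enclosing these in a single one, we find a ball $B_i$
as above. So each of our generators is trivial, or it is the element
$z^{\pm1}$ of some system, transported to the base point along a marked path.

\begin{lem}
\label{lem:systems}
Any two systems are joined by a path of systems, and this path can be chosen
in any homotopy class of paths of plane fields.
\end{lem}

\begin{proof}
After an isotopy, the two systems have the same balls and discs, and agree
near the discs and the boundary spheres. Now apply (F2) outside the balls and
(F4) inside.

It remains to realise all of $\pi_1(P)$ by loops of systems. The successive
obstructions to contracting a loop in $P$ lie in
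\[ H^1(M;\pi_2(S^2)),\qquad H^2(M;\pi_3(S^2)),\qquad H^3(M;\pi_4(S^2)).\]
For the first group we use the loop of tight structures found
in~\cite{dige10}, in each summand $S^1\times S^2$ and away from the balls.
Its monodromy changes the rotation number of a Legendrian circle
$S^1\times\{*\}$ by~$2$. So the family has Euler number $\pm2$ on the torus
swept out by this circle, and its Gauss map has degree $\pm1$ there. For the
second group, drag $B_1$ along a closed curve by a contact isotopy
of~$\xist$. Since $B_1$ has defect~$1$, the obstruction is Poincar\'e dual to
that curve, up to sign. The third group is realised by loops supported in
$B_1\setminus D_1$, by~(F4).
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
Take a system as base point. A marked path between two systems, with the discs
$D_1$ at its ends, is determined up to homotopy by its class as a path of
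plane fields. By Lemma~\ref{lem:systems} it is homotopic to a path of
systems, so it carries the element $z$ of one system to that of the other.
Hence all our generators are powers of a single element~$z$, which is fixed
by the group $G\cong\pi_1(P)$ of marked loops.

For $k\geq2$ we have $\pi_1(\Xi)=G$. For $k=1$, the group $\pi_1(\Xi)$ is
generated by $G$ and~$z$. In either case $z$ generates the kernel, and all of
$\pi_1(\Xi)$ acts trivially on~$z$.

Exchanging $D_1$ and $D_1'$ reflects the cube, and so gives a system with
element~$z^{-1}$. By Lemma~\ref{lem:systems}, a loop in $\Xi$ carries one
system to the other. Thus $z=z^{-1}$. By Proposition~\ref{prop:parity} the
kernel is not trivial, so it is isomorphic to~$\Z_2$.
\end{proof}

\section{On the contactomorphisms of $S^1\times S^2$}
\label{section:cont}
Recall that $\pi_0(\Cont_0)$ is the group of contact isotopy classes of
contactomorphisms that are smoothly isotopic to the identity. For the tight
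structure on $S^1\times S^2$ it is infinite cyclic~\cite{dige10}. Here is the
answer for the structures not covered by \cite{dige10} or~\cite{fern24}.

\begin{cor}
Let $\xi$ be an overtwisted contact structure on $S^1\times S^2$ with
$e(\xi)=0$ and $d(\xi)=d$. If $d\neq1$, then
\[ \pi_1(\Xi)\cong\Z^2\oplus\Z_2,\qquad
\pi_0(\Cont_0)\cong\Z\oplus\Z/d\Z\oplus\Z_2 .\]
If $d=1$, then
\[ \pi_1(\Xi)\cong\Z^2\oplus\Z_2\oplus\Z_2,\qquad
\pi_0(\Cont_0)\cong\Z\oplus\Z_2\oplus\Z_2 .\]
\end{cor}

\begin{proof}
The spin gauge group $\mathcal G\cong\Map(M,S^3)$ of $TM$ acts transitively
on the plane fields of Euler class zero. In a trivialisation in which $\xist$
is constant, its stabiliser is $\Map(M,S^1)$, and the inclusion of this
subgroup is null-homotopic. This gives a central extension
\[ 0\to\pi_1(\mathcal G)\to\pi_1(P)\to H^1(M;\Z)\to0 ,\]
with $\pi_1(\mathcal G)\cong\pi_3(S^3)\oplus\pi_4(S^3)=\Z\oplus\Z_2$. So
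$\pi_1(P)\cong\Z^2\oplus\Z_2$. Theorem~\ref{thm:main} now gives
$\pi_1(\Xi)$; for $d=1$ we have just seen that it is the direct product of
$G$ and the kernel.

By Gray stability, $\pi_0(\Cont_0)$ is the cokernel of
$\pi_1(\Diff_0)\to\pi_1(\Xi)$. The group $\pi_1(\Diff_0)$ is generated by the
rotation of $S^1$ and the rotation of $S^2$ about an axis~\cite{hatc81}, and
both circle actions preserve~$\xist$. As a plane field, $\xi$ is homotopic to
$g^d\xist$, where $g\in\mathcal G$ is supported in a ball and has
degree~$\pm1$. Commutators of maps from a $4$-complex to $S^3$ are
null-homotopic. So for either action $\phi_s$, the orbit of $\xi$ represents
$d$ times the class of the loop $(\phi_sg)g^{-1}$ in $\pi_1(\mathcal G)$.

For the rotation of~$S^1$, which carries the ball once around, this class
generates an infinite cyclic summand. For the rotation of $S^2$ it is
trivial. Indeed, a half Lutz twist along a small orbit about the axis gives
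an invariant contact structure with $d=1$, whose orbit is constant even
in~$\Xi$. The cokernels are thus as stated.
\end{proof}

\begin{rem}
In case (b) of Theorem~\ref{thm:main} we have not determined the kernel of
$\iota_\#$ in degrees $j>k$. By Proposition~\ref{prop:flex} it is isomorphic
to $\pi_j(\Xi',\Xi'\setminus\Sigma)$, so computing it would require an
understanding of the more degenerate walls.
\end{rem}

\end{document}
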